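\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
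\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Power-law decay for critical Gaussian percolation]{Power-law decay at criticality for level set percolation of finitely dependent Gaussian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the excursion sets of a stationary Gaussian field on $\Z^d$, $d\ge2$, whose covariance is finitely supported, non-degenerate, symmetric and non-negative. We prove that, at the critical level, the origin is connected to distance $n$ with probability at most $Cn^{-c}$. It follows that the percolation probability vanishes at a H\"older rate at the critical level, and that the subcritical correlation length is polynomially bounded. In dimensions $d\ge3$ the one-arm bound was recently established for independent percolation, by means of exact correlation inequalities that are not available for Gaussian fields.

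The main step is a gluing inequality that holds for every non-degenerate finitely dependent stationary Gaussian field, with no positivity or symmetry. We prove it by comparing two relative entropies along an exploration of the underlying white noise.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The excursion sets of a Gaussian field with short-range correlations are expected to share the critical behaviour of Bernoulli percolation. In dimension three and higher much is now known about them away from the critical level, but very little at that level.

To set up the question, let $f$ be a centred stationary Gaussian field on $\Z^d$, $d\ge2$, with covariance $\kappa(x)=\E[f(0)f(x)]$. Given $\ell\in\R$, call a site $x$ \emph{open} if $f(x)\ge-\ell$, and let $\omega_x$ be the indicator of this event. We write $\{X\lr Y\text{ in }\Lambda\}$ for the event that a nearest-neighbour path of open sites of $\Lambda$ joins a site of $X$ to a site of $Y$. With $\Lambda_n=\{-n,\dots,n\}^d$ and $\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$, set
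\[
\pi_\ell(n)=\Pro[0\lr\partial\Lambda_n\text{ in }\Lambda_n],\qquad \theta(\ell)=\lim_{n\to\infty}\pi_\ell(n),\qquad \ell_c=\inf\{\ell:\theta(\ell)>0\}.
\]
The transition at $\ell_c$ is expected to be governed by power laws:
\begin{itemize}
\item At $\ell=\ell_c$, the one-arm probability $\pi_\ell(n)$ decays like a power of $n$;
\item Near $\ell_c$, both $\theta(\ell)$ and the correlation length behave like powers of $|\ell-\ell_c|$.
\end{itemize}
The purpose of this paper is to prove polynomial upper bounds of both kinds, in every dimension, for fields with an arbitrary finite range of dependence.

\subsection{Gaussian fields and critical percolation}

The rigorous study of the model goes back to Molchanov and Stepanov \cite{MS83}. In the plane, Russo--Seymour--Welsh theory gives polynomial decay at criticality for many positively correlated fields \cite{BG17,MV20,KST23}, and the near-critical window is known to have polynomial size \cite{MV20}. For $d\ge3$ the transition is known to be sharp for the Gaussian free field \cite{DGRS23} and for a large class of short-range fields \cite{Sev22}, and there are \emph{lower} bounds on the critical one-arm probability \cite{DM23}. These results give no upper bound at $\ell_c$. Upper bounds are known for the free field on the metric graph \cite{DW20}, but they depend on exact formulae specific to that model.

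Until recently the same was true of Bernoulli percolation in dimensions $3\le d\le10$. Kozma and Nitzan \cite{KN24} reduced the absence of critical percolation to an inequality on finite graphs, which was proved in 2026 \cite{Led26,Ope26} and also holds for the random-cluster model \cite{Jor26}. Wu and Yang \cite{WY26} then found a second proof of the absence of critical percolation. Finally, Feng \cite{Fen26} obtained polynomial decay of the critical one-arm probability for bond percolation; a similar result, announced independently by Demin, is discussed in that paper.

Feng's work is the closest to ours. Its main tool compares the cluster of a vertex with deterministic paths, and is proved by an induction on the edges that uses the van den Berg--H\"aggstr\"om--Kahn inequality \cite{BHK06}. The induction has no evident analogue for a correlated field. The closed boundary of a cluster then affects the field beyond it, in a way that is not monotone in the cluster.

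\subsection{Statement of the main results}

The first two assumptions are in force throughout the paper.

\begin{assumption}[Finite range]\label{a.fr}
The covariance $\kappa$ has finite support.
\end{assumption}

\begin{assumption}[Non-degeneracy]\label{a.nd}
The spectral density $\hat\kappa(u)=\sum_x\kappa(x)e^{i\langle x,u\rangle}$ is strictly positive on $\R^d$.
\end{assumption}

Finite range implies that $\ell_c$ is finite \cite{LSS97}. For our first two theorems we also need the following.

\begin{assumption}[Symmetry and positivity]\label{a.sp}
The covariance $\kappa$ is non-negative, and is invariant under permutations and sign changes of the coordinates.
\end{assumption}

\begin{theorem}[Power-law decay at the critical level]\label{t.main}
Let $d\ge2$ and suppose that Assumptions \ref{a.fr}--\ref{a.sp} hold. Then there exist $c,C>0$ such that, for all $n\ge1$,
\[
\pi_{\ell_c}(n)\le Cn^{-c}.
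\]
In particular $\theta(\ell_c)=0$.
\end{theorem}

\begin{theorem}[Polynomial bounds near the critical level]\label{t.near}
Under the same assumptions there exist $c,C>0$ such that, for all $t\in(0,1]$ and $n\ge1$,
\[
\theta(\ell_c+t)\le Ct^c\qquad\text{and}\qquad \pi_{\ell_c-t}(n)\le C\exp(-c\,t^Cn).
\]
\end{theorem}

Both theorems rest on a gluing inequality. Call a finite set $\Lambda\subset\Z^d$ \emph{taut} if any two sites $x,y\in\Lambda$ are joined inside $\Lambda$ by a path of length $\|x-y\|_1$. Boxes are taut.

\begin{theorem}[Gluing]\label{t.glue}
Suppose that Assumptions \ref{a.fr} and \ref{a.nd} hold, and let $\ell_0>0$. There exists $a\in(0,1]$ such that, for every $|\ell|\le\ell_0$, every taut $\Lambda$ and all $O,A,T\subset\Lambda$,
\[
\Pro[\,O\lr A\text{ in }\Lambda,\ O\nlr T\text{ in }\Lambda\,]\le\max_\gamma\,\Pro[\,\gamma\nlr T\text{ in }\Lambda\,]^a,
\]
where the maximum is over deterministic paths $\gamma\subset\Lambda$ from $O$ to $A$.
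\end{theorem}

\begin{remark}
Theorem \ref{t.glue} does not use Assumption \ref{a.sp}, and so applies to fields that violate the FKG inequality. For independent bond percolation the inequality is due to Feng \cite{Fen26}, with $a=1/3$. Our exponent depends on $\kappa$ and $\ell_0$, and we have made no attempt to optimise it.
\end{remark}

\begin{remark}
There is no smallness condition in these results: the range of dependence may be arbitrarily large, and the minimum of $\hat\kappa$ arbitrarily small.
\end{remark}

\subsection{A family of examples}

Let $q\ge0$ be finitely supported and invariant under the symmetries of the lattice, and let $\zeta$ and $W$ be independent discrete white noises. Then $f=\sigma\zeta+q\star W$ satisfies all our assumptions for every $\sigma>0$. So does the field with covariance $\sum_{k\le L}p_k(0,\cdot)$, where $p_k$ is the transition kernel of the lazy random walk; such fields serve as finite-range approximations to the free field in \cite{DGRS23}. A third example is the sampled and truncated Bargmann--Fock covariance $e^{-\varepsilon^2|x|^2/2}\un_{|x|\le L}$, for any $\varepsilon>0$ and all sufficiently large $L$.

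\subsection{Fields of infinite range}

Our constants deteriorate with the range, and the results do not pass to the limit $L\to\infty$ in these examples. In particular we prove nothing about the untruncated Bargmann--Fock field or the Gaussian free field. The obstacle is in Section \ref{s.noise}, where carrying a cluster across a distance $r$ has a cost at least exponential in $r$.

\subsection{Overview of the rest of the paper}

Section \ref{s.over} describes the method. Section \ref{s.gauss} contains the Gaussian estimates, and Section \ref{s.glue} the proof of Theorem \ref{t.glue}. In Section \ref{s.first} we show that the failure of Theorem \ref{t.main} would imply a strong connection property at a single scale. In Section \ref{s.final} we propagate this property to all scales and complete the proofs.

\section{Overview of the method and outline of the proof}\label{s.over}

\subsection{Two relative entropies}

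On the event $\{O\lr A\}$ we select a random open path in the manner of \cite{Fen26}. Conditioning on this path tilts the law of the field, and the tilted law $\widehat\Pro$ has a convenient description: the branches leaving the path are coloured red or blue at random, and branches of different colours may not meet. Let $V=\{O\nlr T\}$ and $\Q=\widehat\Pro[\,\cdot\mid V]$. We explore the cluster of $T$, and compare $\Q$ with two other laws.
\begin{itemize}
\item Under $\Q$ the exploration never reaches the selected path $\gamma$. So its entropy relative to $\Pro$ is at least $-\log\Pro[\gamma\nlr T]$.
\item The entropy of $\Q$ relative to $\widehat\Pro$ equals $-\log\widehat\Pro[V]$.
\end{itemize}
Theorem \ref{t.glue} follows if the first entropy is at most a constant times the second, and we check this one step at a time. A step is biased under $\Q$ only if the cluster of $O$ comes close to it. When that happens, there is a definite chance that all the nearby branches are red. Given the blue branches, $\widehat\Pro$ is unbiased away from them, and so the same bias is also counted by the second entropy.

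Relative entropy along an exploration was used for a different purpose in \cite{DM23}. The symmetry between two separated clusters is also exploited, through a weighted induction, in \cite{WY26}.

\subsection{Exploring the white noise}

We write $f$ as a finite moving average of white noise plus an independent variable at each site. Before revealing the state of a site we reveal the noise on which it depends, which prevents information from crossing the explored region.

The difficulty is that the noise is unbounded, so a revealed value may make the neighbouring sites almost deterministic. We therefore reveal everything around a value that exceeds a threshold $M$, and this may uncover further such values. Each of them has probability about $e^{-M^2/2}$. However, a local modification next to previously revealed noise costs $e^{CM^2}$, which is too much. The remedy is to look for large values well ahead of the revealed region, where a modification costs only $e^{CM}$.

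\subsection{Outline of the proof}

There are three steps.
\begin{enumerate}
\item (Gluing) We prove Theorem \ref{t.glue}.
\item (A single scale) If $\pi_{\ell_c}$ has no polynomial bound, then it is almost constant over long ranges of scales. As in \cite{Fen26}, a second moment argument then shows that every deterministic path connects far away. Gluing allows us to steer these connections.
\item (Bootstrapping) Gluing along parallel slabs squares the failure probability at each scale. This yields percolation at a level below $\ell_c$, a contradiction.
\end{enumerate}

\section{Gaussian techniques}\label{s.gauss}

In this section and the next we fix $\ell_0$ and assume that $|\ell|\le\ell_0$. Constants $c,C>0$ may change from line to line, and depend only on $d$, $\kappa$ and $\ell_0$.

\subsection{The white-noise representation}

\begin{lemma}\label{l.rep}
There exist $\sigma>0$ and finitely many finitely supported $q_j:\Z^d\to\R$ such that $f$ has the law of $\sigma\zeta+\sum_jq_j\star W^j$, where $\zeta$ and the $W^j$ are independent families of i.i.d.\ standard Gaussians.
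\end{lemma}

\begin{proof}
This is a case of the factorisation theorem of \cite{Dri04}; here is a direct argument. Choose $\sigma$ with $\hat\kappa\ge3\sigma^2$. The function $(\hat\kappa-2\sigma^2)^{1/2}$ is smooth and even. Hence there is a real even trigonometric polynomial $P$ such that the Fourier coefficients $g(v)$ of $\hat\kappa-2\sigma^2-P^2$ satisfy $\sum_v|g(v)|\le\sigma^2$. Then
\[
\hat\kappa(u)-\sigma^2=P(u)^2+\Big(\sigma^2+g(0)-\sum_{v\ne0}|g(v)|\Big)+\sum_{v\ne0}\frac{|g(v)|}{2}\,\big|1+\operatorname{sgn}(g(v))e^{i\langle v,u\rangle}\big|^2,
\]
which is a finite sum of terms $|\hat q_j(u)|^2$ with $q_j$ real.
\end{proof}

After rescaling $f$ we may assume that $\sigma=1$. Fix a taut set $\Lambda$. We write $\dist$ for its graph distance, which equals the $\ell^1$ distance, and $N_s(X)$ for the set of sites of $\Lambda$ within distance $s$ of $X$.

Attach each variable $W^j_u$ that affects $f|_\Lambda$ to a site of $\Lambda$ nearest to $u$. Adding dummy variables if necessary, we obtain i.i.d.\ standard Gaussian vectors $W_z\in\R^m$, $z\in\Lambda$, such that
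\begin{equation}\label{e.rep}
\omega_x=\un_{\zeta_x+\psi_x\ge0},\qquad \psi_x=\ell+\sum_{z\in N_\rho(x)}\langle q_{x,z},W_z\rangle,\qquad x\in\Lambda.
\end{equation}
The integers $m,\rho\ge1$ and the bound $|q_{x,z}|\le C$ do not depend on $\Lambda$. We also take $\rho$ so large that $\kappa(x)=0$ for $\|x\|_\infty>\rho$. Given $W$, the sites are independent and $x$ is open with probability $p_x=\Phi(\psi_x)$, where $\Phi$ is the standard normal distribution function.

\subsection{Finite energy under partial information}

Let $M\ge1$, to be chosen later, and put $H=3\lceil M^{1/d}\rceil$. The constants $c,C$ never depend on $M$. A site $z$ is \emph{large} if $\|W_z\|_\infty>M$.

\begin{definition}\label{d.exp}
An \emph{exposure} consists of sets $\cW,\cS\subset\Lambda$, the values $(W_z)_{z\in\cW}$ and $(\omega_y)_{y\in\cS}$, and the list of large sites in $N_H(\cW)$, subject to:
\begin{enumerate}
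\item[(E1)] $N_\rho(\cS)\subset\cW$;
\item[(E2)] $N_{3\rho}(z)\subset\cW$ for every large $z\in N_H(\cW)$.
\end{enumerate}
A site $y\notin\cS$ is \emph{tame} if $N_\rho(y)\cap\cW$ contains no large site.
\end{definition}

Given an exposure, the variables $(W_z)_{z\notin\cW}$ and $(\zeta_y)_{y\notin\cS}$ are independent. They are standard Gaussians, except that $W_z$ is conditioned not to be large when $z\in N_H(\cW)$. We write $\Pro_*$ and $\E_*$ for this conditional law. A configuration $\omega\in\{0,1\}^\Lambda$ is \emph{compatible} if it has the exposed values on $\cS$.

\begin{lemma}\label{l.mom}
For every exposure, every tame site $y_0$ and every compatible $\omega$,
\[
\E_*[\psi_{y_0}^2\mid\omega]\le C\big(1+M^2e^{-c\dist(y_0,\cW)}\big).
\]
\end{lemma}

\begin{proof}
Let $\mu_y=\sum_{z\in\cW\cap N_\rho(y)}\langle q_{y,z},W_z\rangle$, and let $\mathcal U$ be the set of $y$ with $N_\rho(y)\not\subset\cW$. By (E1) and (E2), the sites of $\mathcal U$ are tame. Every tame $y$ satisfies $|\mu_y|\le CM\un_{\dist(y,\cW)\le\rho}$.

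Put $s_y=(2\omega_y-1)\psi_y$. Given $\omega$, the vector $(W_z)_{z\notin\cW}$ has density proportional to
\[
\prod_{z\notin\cW}e^{-|W_z|^2/2}\prod_{y\in\mathcal U}\Phi(s_y)
\]
on a product of intervals, each equal to $\R$ or $[-M,M]$. Multiply this density by one coordinate, differentiate in that coordinate, and integrate. The boundary terms are non-negative. Summing over the coordinates of $W_z$ and writing $h=\Phi'/\Phi\ge0$, we get
\[
\E_*[|W_z|^2\mid\omega]\le m+\E_*\Big[\sum_{y\in\mathcal U\cap N_\rho(z)}h(s_y)(2\omega_y-1)\langle q_{y,z},W_z\rangle\Bigm|\omega\Big].
\]
Let $L\ge\rho$ and $w_z=e^{-\dist(z,y_0)/L}$, so that $|w_z-w_y|\le Cw_y/L$ for $z\in N_\rho(y)$. Multiply by $w_z$ and sum over $z\notin\cW$. Inside the expectation, the total contribution of a given $y$ is at most
\[
w_y\,h(s_y)(s_y+b_y),\qquad b_y=|\mu_y|+|\ell|+\frac CL\sum_{z\in N_\rho(y)\setminus\cW}|W_z|.
\]
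We have $h(s)\le C(1+|s|)$ for $s\le0$ and $h(s)\le2\Phi'(s)$ for $s\ge0$. Hence $h(s)(s+b)\le C(1+b^2)$ for all $s\in\R$ and $b\ge0$. So $\Sigma=\sum_{z\notin\cW}w_z\E_*[|W_z|^2\mid\omega]$ satisfies
\[
\Sigma\le C\sum_{z\in\Lambda}w_z+C\sum_{y\in\mathcal U}w_y\mu_y^2+CL^{-2}\Sigma,
\]
with $C$ independent of $L$. Fix $L$ so that $CL^{-2}\le1/2$. Then $\Sigma\le C(1+M^2e^{-\dist(y_0,\cW)/(2L)})$, and the lemma follows from \eqref{e.rep}.
\end{proof}

\begin{lemma}[Finite energy]\label{l.fe}
Let $D$ be a set of tame sites. For every compatible $\omega$,
\[
\Pro_*\big[\omega|_D\bigm|\omega|_{\Lambda\setminus D}\big]\ge\exp\Big(-C\sum_{y\in D}\big(1+M^2e^{-c\dist(y,\cW)}\big)\Big).
\]
\end{lemma}

\begin{proof}
If $\omega'$ agrees with $\omega$ off $D$, then
\[
\frac{\Pro_*[\omega]}{\Pro_*[\omega']}\ge\E_*\Big[\prod_{y\in D}\Phi(-|\psi_y|)\Bigm|\omega'\Big]\ge\exp\Big(-C\sum_{y\in D}\big(1+\E_*[\psi_y^2\mid\omega']\big)\Big)
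\]
by Jensen's inequality. Apply Lemma \ref{l.mom} and sum over the $2^{|D|}$ choices of $\omega'$.
\end{proof}

\section{The gluing inequality}\label{s.glue}

We prove the following refinement of Theorem \ref{t.glue}, which implies it on taking $\Lambda'=\Lambda$ and averaging over $\Gamma$.

\begin{proposition}\label{p.glue}
There exists $a\in(0,1]$ with the following property. Let $\Lambda$ be taut and let $O,A\subset\Lambda'\subset\Lambda$. On the event $\{O\lr A\text{ in }\Lambda'\}$ one can define a random set $\Gamma\subset\Lambda'$, depending only on $\omega|_{\Lambda'}$ and on independent randomness, which contains a path from $O$ to $A$ and satisfies
\[
\Pro[\,O\nlr T\text{ in }\Lambda\mid\Gamma=\gamma\,]\le\Pro[\,\gamma\nlr T\text{ in }\Lambda\,]^a
\]
for every $T\subset\Lambda$ and every possible value $\gamma$ of $\Gamma$.
\end{proposition}

\subsection{Selecting a path}

The construction in this subsection, including Lemma \ref{l.sel}, is that of Feng \cite{Fen26}, adapted to sites.

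Form a graph $G$ as follows. Replace each $x\in\Lambda'$ by a chain $\tau_x$ of $2d+2$ nodes. Add a chain $\tau_O$ of $|O|$ nodes, one end of which is the \emph{source}, and one further node, the \emph{sink}. Add an edge between $\tau_x$ and $\tau_y$ for each pair of neighbours $x,y$, between $\tau_x$ and $\tau_O$ for each $x\in O$, and between $\tau_x$ and the sink for each $x\in A$. Choose the endpoints so that no node other than the sink receives two of these added edges. An edge of $G$ is \emph{open} if every site whose chain it meets is open; the edges inside $\tau_O$ are always open.

If $O\lr A$ in $\Lambda'$, run a self-avoiding walk from the source to the sink. At each step it chooses uniformly among the open edges that lead to an unvisited node from which the sink can be reached by an open path avoiding all visited nodes. Let $\Gamma^*$ be the resulting path, and $\Gamma$ the set of sites whose chains it visits. The portion of $\Gamma^*$ after its last visit to $\tau_O$ shows that $\Gamma$ contains a path from $O$ to $A$.

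Fix a possible value $\gamma^*=(v_0,\dots,v_k)$ of $\Gamma^*$, with site set $\gamma$, and let $S=\{v_0,\dots,v_{k-1}\}$. A \emph{branch} is a component, meeting $S$, of the graph formed by the open edges that are not on $\gamma^*$. Let $b(\omega)$ be the number of branches that do not contain the sink.

\begin{lemma}\label{l.sel}
We have $\Pro[\Gamma^*=\gamma^*\mid\omega]=\un_{\gamma\text{ is open}}\,2^{b(\omega)-k}$.
\end{lemma}

\begin{proof}
Suppose that $\gamma$ is open. Each $v_i\in S$ has at most one edge off $\gamma^*$. So the walk has at most two options at $v_i$, and no node of $S$ is interior to a self-avoiding path within a branch.

If there is a second option at $v_i$, follow it towards the sink until it first returns to $\gamma^*$. This shows that the branch of $v_i$ contains some $v_j$ with $j>i$. Conversely, a self-avoiding path within the branch from $v_i$ to such a $v_j$ avoids $v_0,\dots,v_{i-1}$, and provides a second option. Thus there is a single option precisely at the last node of $S$ in each branch that does not contain the sink.
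\end{proof}

Colour the nodes of $S$ red or blue, uniformly and independently of $(W,\zeta)$, and colour the sink red. Given $\omega$, the probability that no branch contains both colours is $2^{b(\omega)-k}$. Let $\widehat\Pro$ be the joint law of $(W,\zeta)$ and the colours, conditioned on this event and on $\gamma$ being open. By Lemma \ref{l.sel}, the law of $(W,\zeta)$ under $\widehat\Pro$ is $\Pro[\,\cdot\mid\Gamma^*=\gamma^*]$.

Put $V=\{O\nlr T\text{ in }\Lambda\}$. It suffices to prove that
\begin{equation}\label{e.goal}
-\log\Pro[\gamma\nlr T\text{ in }\Lambda]\le-C\log\widehat\Pro[V].
\end{equation}
We may assume that $\widehat\Pro[V]>0$, and we set $\Q=\widehat\Pro[\,\cdot\mid V]$. The law of $(W,\zeta)$ under $\Q$ has density proportional to
\[
F(\omega)=\un_{\gamma\text{ is open}}\,2^{b(\omega)}\,\un_V
\]
with respect to $\Pro$.

Let $X$ be the set of open sites connected to $O$ in $\Lambda$, and let $\overline X=O\cup N_1(X)$. We use the following facts.
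\begin{enumerate}
\item[(F1)] For $D\subset\Lambda$, the event $\{\overline X\cap D\ne\emptyset\}$ does not depend on $\omega|_D$. On its complement, $F$ does not depend on $\omega|_D$ either.
\item[(F2)] Changing the state of one site changes $b$ by at most $C$.
\end{enumerate}
For (F1), note that $\overline X$ misses $D$ if and only if $O$ misses $D$ and the cluster of $O$ in $\Lambda\setminus D$ has no neighbour in $D$. Note also that $F$ is a function of $X$, since $\gamma$ is open exactly when $\gamma\subset X$. Fact (F2) holds because a site controls boundedly many edges of $G$.

Finally, let $\cY$ record the colours of $S$ and the set of nodes in blue branches. Let $\overline Y$ be the set of sites whose chain contains, or is adjacent in $G$ to, a node of a blue branch.
\begin{enumerate}
\item[(Y1)] Under $\widehat\Pro$, given $\cY$, the law of $(W,\zeta)$ is $\Pro$ conditioned on an event that depends only on $\omega|_{\gamma\cup\overline Y}$.
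\item[(Y2)] Under $\Q$ we have $\overline Y\subset\overline X$, and $\Q[x\notin\overline Y\mid W,\zeta]\ge c_0:=2^{-4d-4}$ for every site $x$.
\end{enumerate}
For (Y1), the blue branches are determined by the edges incident to them, and they in turn determine whether some branch has two colours. For (Y2), given $(W,\zeta)$ the $b$ branches that avoid the sink have independent uniform colours, and at most $4d+4$ of them come within distance one of $\tau_x$.

\subsection{The exploration}

We explore the cluster of $T$ in $\Lambda$, starting from the empty exposure. Let $\cF_t$ be the information available after $t$ steps, and write $\Pro_t$, $\E_t$ and $\Q_t$ for conditioning on $\cF_t$. A site is \emph{active} if it is not in $\cS$, and either belongs to $T$ or is adjacent to an open site of $\cS$. Set
\[
\beta_t(x)=\Q_t[x\in\overline X].
\]
As long as there are active sites we proceed as follows, breaking ties by a fixed ordering.

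\begin{enumerate}
\item If some active $x$ has $N_\rho(x)\subset\cW$, make a \emph{site step}: reveal $\omega_x$ and add $x$ to $\cS$.
\item Otherwise choose an active $x$ that maximises $\beta_t(x)$, and make a \emph{noise step}, as follows.
\begin{enumerate}
\item Add $N_\rho(x)$ to $\cW$.
\item Reveal which sites of $N_H(\cW)$ are large, and add $N_{3\rho}(z)$ to $\cW$ for each large $z$. Repeat until (E2) holds.
\item Reveal $W$ on the new part of $\cW$.
\end{enumerate}
The next step is then the site step at this $x$.
\end{enumerate}
On histories that are impossible under $\Q$, the choice of $x$ is arbitrary.

After each step we have an exposure, and $\Pro_t$ is the corresponding law $\Pro_*$. Every open site of $\cS$ is connected to $T$, and hence so is every open active site. The procedure stops within $2|\Lambda|$ steps, having found the whole cluster of $T$.

Write $\Ent(\cdot\,|\,\cdot)$ for relative entropy. Let $e_t$ be the entropy of the outcome of step $t+1$ under $\Q_t$, relative to its law under $\Pro_t$. The event $\{\gamma\nlr T\text{ in }\Lambda\}$ is determined by the exploration and has $\Q$-probability one. By the chain rule,
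\begin{equation}\label{e.lower}
-\log\Pro[\gamma\nlr T\text{ in }\Lambda]\le\E_\Q\sum_te_t.
\end{equation}

\subsection{Site steps}

For $p\in(0,1)$ and $\beta\in[0,1]$, let $k(p,\beta)$ be the entropy of a Bernoulli law of parameter $p(1-\beta)$ relative to one of parameter $p$. Thus
\[
k(p,\beta)=p\,\varphi(-\beta)+(1-p)\,\varphi\Big(\frac{p\beta}{1-p}\Big),\qquad \varphi(u)=(1+u)\log(1+u)-u=u^2\int_0^1\frac{1-s}{1+su}\,ds.
\]
The ratio $\varphi(u)/u^2$ is decreasing, and lies in $[1/2,1]$ for $u\in[-1,0)$. Hence $k$ is increasing in $\beta$, and
\begin{equation}\label{e.k}
k(p,\beta)\ge\tfrac12p\beta^2,\qquad k(p,s\beta)\ge\tfrac12s^2k(p,\beta)\quad\text{for }s\in[0,1].
\end{equation}

\begin{lemma}\label{l.site}
If step $t+1$ is a site step at $x$, then $e_t=k(p_x,\beta_t(x))$. Moreover,
\[
\E_\Q\sum_{\textup{site steps}}e_t\le-C\log\widehat\Pro[V].
\]
\end{lemma}

\begin{proof}
Write $\beta=\beta_t(x)$. Under $\Pro_t$ the site $x$ is open with probability $p_x$, independently of the other sites. If $x\notin\overline X$ then $F$ does not depend on $\omega_x$, by (F1). If $x\in\overline X$ and $x$ is open, then $O\lr T$ and $F=0$. Therefore $\Q_t[\omega_x=1]=p_x(1-\beta)$, which is the first claim.

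For the second claim, apply the chain rule to $\Ent(\Q\,|\,\widehat\Pro)=-\log\widehat\Pro[V]$, revealing first $\cY$ and then the exploration. Discarding non-negative terms gives
\begin{equation}\label{e.chain}
-\log\widehat\Pro[V]\ge\E_\Q\sum_{\text{site steps}}\Ent\big(\Q_t[\omega_x\in\cdot\mid\cY]\bigm|\widehat\Pro_t[\omega_x\in\cdot\mid\cY]\big).
\end{equation}
Under $\Q$ an active site is never in $\gamma$. So, on the event $\{x\notin\overline Y\}$, fact (Y1) shows that $\zeta_x$ is independent of the conditioning, and $\widehat\Pro_t[\omega_x=1\mid\cY]=p_x$.

Let $\beta'=\Q_t[x\in\overline X\setminus\overline Y]$. By (Y2) we have $\beta'\ge c_0\beta$ and $\Q_t[x\notin\overline Y]=1-\beta+\beta'\ge c_0$. Under $\Q$, if $x$ is open then $x\notin\overline X$, and so $x\notin\overline Y$. Hence
\[
\Q_t[\omega_x=1\mid x\notin\overline Y]=\frac{p_x(1-\beta)}{1-\beta+\beta'}=p_x(1-\beta''),\qquad \beta''=\frac{\beta'}{1-\beta+\beta'}\ge c_0\beta.
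\]
By convexity of relative entropy and \eqref{e.k}, the $\Q_t$-expectation of the summand in \eqref{e.chain} is at least $c_0k(p_x,c_0\beta)\ge c_0^3e_t/2$.
\end{proof}

\subsection{Noise steps}\label{s.noise}

\begin{lemma}\label{l.noise}
If $M$ is sufficiently large, there is a constant $C_M$ such that $e_t\le C_M\beta_t(x)^2$ whenever step $t+1$ is a noise step at $x$.
\end{lemma}

\begin{proof}
Take $M$ so large that $H\ge12\rho$. Let $\cW$ and $\cS$ be the sets at the start of the step, let $\xi$ be its outcome, and let $\cB$ be the set of large sites that it discovers. Given $\cB$, the new value of $\cW$ is $\cW'=\cW\cup N_\rho(x)\cup N_{3\rho}(\cB)$. The variables inspected are indexed by
\[
(\cW'\setminus\cW)\cup I,\qquad\text{where } I=N_H(\cW')\setminus N_H(\cW)\supset\cB.
\]
Let $U$ be the $\rho$-neighbourhood of this index set. Conditioning on $\xi$ does not alter the law of $\omega|_{\Lambda\setminus U}$.

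\smallskip
\emph{Step 1: Geometry.} Define $D=D_1\cup D_2\cup D_3$, where
\[
D_1=\bigcup_{z\in N_\rho(x)\setminus\cW}N_\rho(z),\qquad D_2=\bigcup_{z\in I\cap N_{H+\rho}(x)}N_{H+\rho}(z),\qquad D_3=\bigcup_{z\in I}N_{2H/3}(z).
\]
Then $U\subset D$, and $D$ has the following properties.

First, $D$ is connected and contains $x$. Indeed, $D_1$ is non-empty, and every ball in $D_1$ or $D_2$ contains $x$. A site $z\in I$ is either within $H+\rho$ of $x$, or within $H+3\rho\le4H/3$ of a site of $\cB$ found before it. In the latter case the two balls of $D_3$ intersect.

Second, $D\cap\cS=\emptyset$. By (E1), a site outside $\cW$ is at distance more than $\rho$ from $\cS$, and a site outside $N_H(\cW)$ is at distance more than $H+\rho$ from $\cS$.

Third, every site of $\widehat D=N_1(D)\setminus\cS$ is tame. By (E2), the large sites of $\cW$ are at distance more than $3\rho$ from any site outside $\cW$, and more than $H+3\rho$ from any site of $I$.

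Finally, $|N_1(D_1\cup D_2)|\le CM$ and $|\widehat D|\le CM(1+|\cB|)$, while $\dist(N_1(D_3),\cW)\ge H/3$. For large $M$ we have $M^2e^{-cH/3}\le1$. So Lemma \ref{l.fe} gives, for every compatible $\omega$,
\begin{equation}\label{e.fe}
\Pro_t\big[\omega|_{\widehat D}\bigm|\omega|_{\Lambda\setminus\widehat D}\big]\ge e^{-CM^3-CM|\cB|}.
\end{equation}

\smallskip
\emph{Step 2: Extending the cluster of $O$.} Let $E=\{\overline X\cap U\ne\emptyset\}$, and let $E'$ be the event that $\overline X$ contains an active site of $D$. We claim that, for each compatible $\omega\in E$ with $F(\omega)>0$, there is an $\omega'\in E'$ that agrees with $\omega$ off $\widehat D$ and satisfies
\begin{equation}\label{e.surg}
F(\omega')\ge2^{-C|\widehat D|}F(\omega).
\end{equation}

Take a path in $D$ from a site of $\overline X(\omega)$ to $x$. Let $x'$ be its first active site, and let $\chi$ be the set of sites that precede $x'$. If $\chi$ is empty, take $\omega'=\omega$. Otherwise, open the sites of $\chi$ and close all their neighbours outside $\chi\cup X(\omega)$.

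The sites of $\chi$ are neither in $\cS$ nor active. So they are not in $T$, and their neighbours in $\cS$ are already closed. Thus only sites of $\widehat D$ have been changed, and $X(\omega')=X(\omega)\cup\chi$. This set contains $\gamma$, avoids $T$ and is adjacent to $x'$. The claim now follows from (F2).

\smallskip
\emph{Step 3: The likelihood ratio.} Let $g$ be the maximum of $F\un_E$ over all ways of changing $\omega$ on $\widehat D$. It is a function of $\omega|_{\Lambda\setminus\widehat D}$, whose law is not affected by $\xi$. Hence both $\E_t[F\un_E]$ and $\E_t[F\un_E\mid\xi]$ are at most $\E_t[g]$. By \eqref{e.fe}, \eqref{e.surg} and the maximality of $\beta_t(x)$,
\[
\E_t[g]\le e^{CM^3+CM|\cB|}\,\E_t[F\un_{E'}]\le e^{CM^3+CM|\cB|}\,|D|\,\beta_t(x)\,\E_t[F].
\]
Also $\E_t[F\un_{E^c}\mid\xi]=\E_t[F\un_{E^c}]$ by (F1). The density of $\xi$ under $\Q_t$ with respect to $\Pro_t$ is $\mathcal L(\xi)=\E_t[F\mid\xi]/\E_t[F]$, and we have shown that
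\[
|\mathcal L(\xi)-1|\le e^{CM^3+CM|\cB|}\beta_t(x).
\]

The set $\cB\cup\{x\}$ is connected by jumps of length at most $H+3\rho$. So there are at most $(CM)^j$ possible sets $\cB$ of size $j$, and each has $\Pro_t$-probability at most $(2me^{-M^2/2})^j$. Bounding entropy by the $\chi^2$-divergence,
\[
e_t\le\E_t\big[(\mathcal L-1)^2\big]\le\beta_t(x)^2\,e^{CM^3}\sum_{j\ge0}\big(CMe^{CM-M^2/2}\big)^j.
\]
The series converges for large $M$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.glue}]
Fix $M$ as in Lemma \ref{l.noise}. Suppose that step $t+1$ is a noise step at $x$, so that step $t+2$ is the site step at $x$. By Lemma \ref{l.site}, \eqref{e.k} and the Cauchy--Schwarz inequality,
\[
\E_\Q[e_{t+1}\mid\cF_t]\ge\tfrac12\E_\Q\big[p_x\beta_{t+1}(x)^2\bigm|\cF_t\big]\ge\tfrac12\E_\Q\big[\sqrt{p_x}\,\un_{x\in\overline X}\bigm|\cF_t\big]^2.
\]
Since $F$ depends only on $\omega$, the conditional law of $W$ given $\omega$ is the same under $\Q_t$ and $\Pro_t$. The site $x$ is tame at time $t$, so Lemma \ref{l.mom} and Jensen's inequality give $\E_t[\sqrt{p_x}\mid\omega]\ge e^{-CM^2}$. Hence $\E_\Q[e_{t+1}\mid\cF_t]\ge e^{-CM^2}\beta_t(x)^2$.

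By Lemma \ref{l.noise}, the expected entropy of each noise step is therefore at most a constant times that of the site step following it. Combining this with \eqref{e.lower} and Lemma \ref{l.site} gives \eqref{e.goal}. It remains to average over the paths $\gamma^*$ with site set $\gamma$.
\end{proof}

\section{A first estimate at a single scale}\label{s.first}

From now on Assumption \ref{a.sp} holds, and $a$ is the exponent of Proposition \ref{p.glue} for $\ell_0=|\ell_c|+1$. We write $|\cdot|$ for the Euclidean norm and $B_r=\{x\in\Z^d:|x|\le r\}$. Diameters are Euclidean.

\begin{definition}
Property $\cP(r,\eta)$ holds at level $\ell$ if every connected set $\gamma\subset B_{10r}\setminus B_{2r}$ of diameter at least $r$ satisfies
\[
\Pro[\,\gamma\nlr B_r\text{ in }\Lambda_{20r}\,]\le\eta.
\]
\end{definition}

\begin{theorem}\label{t.scale}
Suppose that $\sup_nn^\alpha\pi_{\ell_c}(n)=\infty$ for every $\alpha>0$. Then, for each $\eta>0$, property $\cP(r,\eta)$ holds at level $\ell_c$ for arbitrarily large integers $r$.
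\end{theorem}

Throughout this section we work at level $\ell_c$ under this hypothesis, and write $\pi=\pi_{\ell_c}$. For each $\alpha\in(0,1/4]$, the sequence $n^\alpha\pi(n)$ attains new maxima infinitely often. So there are arbitrarily large $R$ such that
\begin{equation}\label{e.rec}
\pi(k)\le\pi(R)(R/k)^\alpha\qquad\text{for all }1\le k\le R.
\end{equation}

The boundary $\partial\Lambda_n$ is covered by the $J=d2^d$ \emph{facets}
\[
\{y\in\partial\Lambda_n:\ \epsilon_iy_i=n,\ \epsilon_jy_j\ge0\text{ for all }j\},\qquad 1\le i\le d,\quad \epsilon\in\{-1,1\}^d,
\]
which are images of one another under lattice symmetries. An \emph{$N$-arm from $x_0$} is a deterministic path in $x_0+\Lambda_N$ from $x_0$ to $x_0+\partial\Lambda_N$.

\subsection{A second moment estimate}

\begin{lemma}\label{l.second}
Suppose that \eqref{e.rec} holds, and let $1\le s\le N\le R$. Let $\mathcal G\subset\{0\lr\partial\Lambda_s\text{ in }\Lambda_s\}$ be an event determined by $\omega|_{\Lambda_s}$ and independent randomness, with $\Pro[\mathcal G]\ge\pi(R)/J$. Let $\mathcal H$ be an event determined by $\omega$, with $\Pro[\mathcal H^c\mid\mathcal G]\le\delta$. Then, for every $N$-arm $\gamma$, the probability that no translate $\mathcal H_x$ with $x\in\gamma$ occurs is at most
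\[
2\delta+C\sqrt{sR}/N.
\]
\end{lemma}

\begin{proof}
Let $x_0$ be the starting point of $\gamma$, and choose $x_1,\dots,x_N\in\gamma$ with $\|x_i-x_0\|_\infty=i$. Let $\mathcal G_i$ be the translate of $\mathcal G$ by $x_i$, with independent auxiliary randomness for each $i$. Put $Z=\sum_i\un_{\mathcal G_i}$.

Let $k=|i-j|$. If $k>2s+\rho$, then $\mathcal G_i$ and $\mathcal G_j$ are independent. Otherwise let $u=\lfloor(k-\rho-1)/2\rfloor\le s$. If $u\ge1$, independence in two boxes of radius $u$ gives $\Pro[\mathcal G_i\cap\mathcal G_j]\le\pi(u)^2$. If $u<1$, we use the bound $1\le C\pi(R)R^{1/4}$, which follows from \eqref{e.rec}. In both cases
\[
\Pro[\mathcal G_i\cap\mathcal G_j]\le C\pi(R)^2\big(R/(1+k)\big)^{1/2}.
\]
Hence $\Var Z\le CN\pi(R)^2\sqrt{sR}$, while $\E Z\ge N\pi(R)/J$. By Chebyshev's inequality, $\Pro[Z\le\E Z/2]\le C\sqrt{sR}/N$.

The number of $i$ for which $\mathcal G_i$ occurs but $\mathcal H_{x_i}$ does not has mean at most $\delta\,\E Z$. So it exceeds $\E Z/2$ with probability at most $2\delta$.
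\end{proof}

\subsection{Steering}

\begin{proposition}\label{p.steer}
For each $\delta>0$ there are arbitrarily large $n$ such that the following holds with $h=\lfloor n/(4d)\rfloor$. For every facet $\Delta$ of $\partial\Lambda_n$ and every $h$-arm $\gamma$,
\[
\Pro[\,x\lr x+\Delta\text{ in }x+\Lambda_n\text{ for some }x\in\gamma\,]\ge1-\delta.
\]
\end{proposition}

\begin{proof}
Let $0<\varepsilon_2<\varepsilon_1<1/(20d)$ and $\alpha\in(0,1/4]$, to be chosen below. Take a large $R$ satisfying \eqref{e.rec}, and set $n=\lfloor R/2\rfloor$ and $s_i=\lceil\varepsilon_iR\rceil$.

Apply Lemma \ref{l.second} with $s=s_2$, $N=s_1$, $\mathcal G=\{0\lr\partial\Lambda_{s_2}\text{ in }\Lambda_{s_2}\}$ and $\mathcal H=\{0\lr\partial\Lambda_R\text{ in }\Lambda_R\}$. By \eqref{e.rec}, $\Pro[\mathcal H^c\mid\mathcal G]\le1-\varepsilon_2^\alpha$. So every set $\gamma'$ that contains an $s_1$-arm from $0$ satisfies
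\[
\Pro[\gamma'\nlr\partial\Lambda_n\text{ in }\Lambda_n]\le\delta_1:=2(1-\varepsilon_2^\alpha)+C\sqrt{\varepsilon_2}/\varepsilon_1.
\]
Since $\kappa\ge0$, decreasing events are positively correlated \cite{Pit82}. Hence there is a facet $\Delta(\gamma')$ with $\Pro[\gamma'\nlr\Delta(\gamma')\text{ in }\Lambda_n]\le\delta_1^{1/J}$.

Now let $\Gamma$ be given by Proposition \ref{p.glue} for $O=\{0\}$, $A=\partial\Lambda_{s_1}$, $\Lambda'=\Lambda_{s_1}$ and $\Lambda=\Lambda_n$. For some facet $\Delta$, the event $\mathcal G$ that $\Gamma$ is defined and $\Delta(\Gamma)=\Delta$ has probability at least $\pi(s_1)/J\ge\pi(R)/J$. By Proposition \ref{p.glue},
\[
\Pro[\,0\nlr\Delta\text{ in }\Lambda_n\mid\mathcal G\,]\le\delta_1^{a/J}.
\]
By symmetry, such an event $\mathcal G$ exists for every facet. A second application of Lemma \ref{l.second}, with $s=s_1$ and $N=h$, bounds the failure probability in the statement by $2\delta_1^{a/J}+C\sqrt{\varepsilon_1}$. Choose $\varepsilon_1$, then $\varepsilon_2$, and then $\alpha$, to make this at most $\delta$.
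\end{proof}

\begin{proof}[Proof of Theorem \ref{t.scale}]
Take $n$ and $h$ from Proposition \ref{p.steer}, for some $\delta\in(0,1)$. Put $r=20d^2n$, $\Lambda=\Lambda_{20r}$ and $\nu=n/(2\sqrt d)$.

We first show that if $r-1\le|x_1|\le10r$, then every $h$-arm $\gamma'$ from $x_1$ satisfies
\begin{equation}\label{e.move}
\Pro[\,\gamma'\nlr B_{|x_1|-\nu}\text{ in }\Lambda\,]\le\delta.
\end{equation}
Let $e=-x_1/|x_1|$, and choose a facet $\Delta$ on which $\langle y,e\rangle\ge n/\sqrt d$. For $x\in\gamma'$ and $y\in\Delta$, the vector $w=x-x_1+y$ satisfies $\langle w,e\rangle\ge3\nu/2$ and $|w|^2\le2dn^2$. Since $\nu|x_1|\ge2dn^2$,
\[
|x+y|^2\le|x_1|^2-3\nu|x_1|+2dn^2\le(|x_1|-\nu)^2.
\]
So \eqref{e.move} follows from Proposition \ref{p.steer}.

Now let $\gamma$ be as in the definition of $\cP$, and choose an $h$-arm $O\subset\gamma$ from some $x_0\in\gamma$. Set $A_k=B_{|x_0|-k\nu}$, and let $k_0$ be the least $k$ with $|x_0|-k\nu\le r$. Then $k_0\le400d^3$. By \eqref{e.move}, $\Pro[O\nlr A_1\text{ in }\Lambda]\le\delta$.

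For $1\le k<k_0$, the set $O$ is at Euclidean distance at least $\nu-\sqrt d\,h\ge\sqrt d\,h$ from $A_k$. So any path from $O$ to $A_k$ contains an $h$-arm from its first site in $A_k$. By \eqref{e.move} and Theorem \ref{t.glue},
\[
\Pro[\,O\lr A_k\text{ in }\Lambda,\ O\nlr A_{k+1}\text{ in }\Lambda\,]\le\delta^a.
\]
Summing over $k$ gives $\Pro[\gamma\nlr B_r\text{ in }\Lambda]\le400d^3\delta^a$, which is at most $\eta$ for small $\delta$.
\end{proof}

\section{Proof of the main results}\label{s.final}

In the next three lemmas, $|\ell-\ell_c|\le1$, $\eta\in(0,1)$, and $r\ge\max\{\rho,d+1\}$ is an integer.

\begin{lemma}[Chaining]\label{l.chain}
Suppose that $\cP(r,\eta)$ holds. Let $z\in\Z^d$, let $e$ be a unit vector, and let $z_k$ be a lattice point nearest to $z+6rke$. Let $O\subset z+B_{r+1}$ be connected with diameter at least $r$. If $j\ge1$ and $\Lambda$ is a taut set containing $z_k+\Lambda_{20r}$ for $0\le k\le j$, then
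\[
\Pro[\,O\nlr z_j+B_r\text{ in }\Lambda\,]\le j\eta^a.
\]
\end{lemma}

\begin{proof}
For each $k$ we have $z_k+B_{2r+1}\subset z_{k+1}+(B_{10r}\setminus B_{2r})$. In particular $O$ fails to connect to $z_1+B_r$ with probability at most $\eta$.

For $k\ge1$, the set $O$ is disjoint from $z_k+B_{2r+1}$. So any path from $O$ to $z_k+B_r$ contains a connected subset of $z_k+B_{2r+1}$ of diameter at least $r$. By $\cP(r,\eta)$, this subset fails to connect to $z_{k+1}+B_r$ with probability at most $\eta$. Apply Theorem \ref{t.glue} and sum over $k$.
\end{proof}

We shall apply this in tilted slabs. If $\lambda$ is a linear form of norm one, $z\in\Z^d$ and $w\ge1$, then $\Lambda_n\cap\{x:|\lambda(x-z)|\le w\}$ is taut. To see this, consider the unit steps that bring a site closer to its destination. If $\lambda$ has the same strict sign on all of them, any of them stays in the slab. Otherwise, one of them moves $\lambda(x-z)$ weakly in the direction of zero, by at most one, and so stays in the slab.

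\begin{lemma}[Bootstrapping]\label{l.boot}
There exist an integer $K\ge20$ and $\eta_0>0$, depending only on $d$ and $a$, such that $\cP(r,\eta)$ implies $\cP(Kr,\eta^2)$ whenever $\eta\le\eta_0$.
\end{lemma}

\begin{proof}
Put $R=Kr$, and let $\gamma\subset B_{10R}\setminus B_{2R}$ be connected with diameter at least $R$. Choose $x_0\in\gamma$ and a path $\gamma'\subset\gamma\cap(x_0+B_{R/4+1})$ from $x_0$ to a site $x_0+w$ with $|w|\ge R/4$.

Since $d\ge2$, there is a point $y\in\R^d$ with $|y|\le R/4$ at distance at least $R/4$ from the line $x_0+\R w$. The vector $v=y-x_0$ satisfies $R\le|v|\le11R$. Computing the area of the parallelogram spanned by $v$ and $w$ in two ways, we see that $w$ is at distance at least $R/176$ from $\R v$. So there is a linear form $\lambda$ of norm one with $\lambda(v)=0$ and $\lambda(w)\ge R/176$.

We can therefore find $N=\lfloor K/(9000\sqrt d)\rfloor$ sites $z^1,\dots,z^N\in\gamma'$ whose images under $\lambda$ are at least $49\sqrt d\,r$ apart. The sets
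\[
\Lambda^i=\Lambda_{20R}\cap\{x:|\lambda(x-z^i)|\le22\sqrt d\,r\}
\]
are taut, and are at mutual $\ell^\infty$ distance more than $\rho$. So the restrictions of $f$ to them are independent.

For each $i$, choose a connected set $O_i\subset\gamma\cap(z^i+B_{r+1})$ of diameter at least $r$. Apply Lemma \ref{l.chain} in $\Lambda^i$, with $z=z^i$, $e=v/|v|$ and $j=\lfloor|v|/(6r)\rfloor\le2K$. All the boxes involved lie in $\Lambda^i$. As $|z^i+v|\le R/2+1$, the final ball lies in $B_{R/2+9r}\subset B_R$. By independence,
\[
\Pro[\gamma\nlr B_R\text{ in }\Lambda_{20R}]\le(2K\eta^a)^N.
\]
Choose $K$ so that $aN\ge3$, and set $\eta_0=(2K)^{-N}$.
\end{proof}

\begin{lemma}\label{l.perc}
There exists $\eta_1>0$, depending only on $d$ and $a$, such that $\cP(r,\eta_1)$ implies $\theta(\ell)>0$.
\end{lemma}

\begin{proof}
Suppose that $\cP(r,\eta)$ holds with $\eta\le\eta_0$. By Lemma \ref{l.boot}, $\cP(r_k,\eta^{2^k})$ holds for all $k\ge0$, where $r_k=K^kr$. Fix $k_0$, let $\Lambda$ be a box that is sufficiently large in terms of $r_{k_0}$, and put $A_k=\Lambda\setminus B_{3r_k}$. Let $O$ be the straight segment from $0$ to $(r,0,\dots,0)$. Lemma \ref{l.chain} with $j=1$ gives $\Pro[O\nlr A_0\text{ in }\Lambda]\le\eta^a$.

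Let $k<k_0$. A path from $z\in O$ to $A_k$ contains a connected subset of $z+B_{r_k+1}$ of diameter at least $r_k$. By Lemma \ref{l.chain} at scale $r_k$ with $j=K$, this subset fails to connect to $A_{k+1}$ with probability at most $K\eta^{a2^k}$. Theorem \ref{t.glue} then gives
\[
\Pro[O\nlr A_{k_0}\text{ in }\Lambda]\le\eta^a+\sum_{k\ge0}\big(K\eta^{a2^k}\big)^a.
\]
For small $\eta$ this is at most $1/2$, uniformly in $k_0$. Hence $O$ meets an infinite cluster with positive probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Suppose that the conclusion fails. By Theorem \ref{t.scale}, property $\cP(r,\eta_1/2)$ holds at level $\ell_c$ for some $r\ge\max\{\rho,d+1\}$. It concerns finitely many events, each depending on finitely many sites, and their probabilities are continuous in $\ell$. So $\cP(r,\eta_1)$ holds at some level $\ell\in(\ell_c-1,\ell_c)$. By Lemma \ref{l.perc} we have $\theta(\ell)>0$, contradicting the definition of $\ell_c$.
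\end{proof}

To deduce Theorem \ref{t.near} we use a Cameron--Martin shift above $\ell_c$, and the OSSS inequality applied to the white noise below it. These are the tools used for the planar near-critical window by Muirhead and Vanneuville \cite{MV20}. The algorithm is that of \cite{DRT19}.

\begin{proof}[Proof of Theorem \ref{t.near}]
Let $\alpha\in(0,1)$ be such that $\pi_{\ell_c}(n)\le Cn^{-\alpha}$, and use the representation \eqref{e.rep} on $\Lambda=\Lambda_n$.

Raising the level by $t$ amounts to shifting $(\zeta_x)_{x\in\Lambda_n}$ by $t$, which changes its law by at most $Ctn^{d/2}$ in total variation. Hence $\theta(\ell_c+t)\le Cn^{-\alpha}+Ctn^{d/2}$. Taking $n=\lceil t^{-1/d}\rceil$ proves the first bound.

Now let $\ell\in[\ell_c-1,\ell_c]$. The OSSS inequality \cite{OSSS05,DRT19} applies to an event determined by an algorithm that queries independent variables. It bounds the variance of the indicator by $\sum_z\delta_z\mathrm{Inf}_z$, where $\delta_z$ is the probability that the variable $z$ is queried and $\mathrm{Inf}_z$ is the probability that resampling it changes the outcome. We apply it to $\{0\lr\partial\Lambda_n\text{ in }\Lambda_n\}$ and the variables $(\zeta_z,W_z)$.

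The algorithm chooses $k\in\{1,\dots,n\}$ uniformly and explores the clusters that meet $\partial\Lambda_k$. It queries $z$ only if some site within distance $\rho+1$ of $z$ lies on, or is connected to, $\partial\Lambda_k$. Thus
\[
\delta_z\le Cn^{-1}\Big(1+\sum_{j\le n}\pi_\ell(j)\Big)\le Cn^{-\alpha}.
\]

If resampling $z$ changes the outcome, then some configuration on $N_\rho(z)$ makes a site of $N_\rho(z)$ pivotal. Lemma \ref{l.fe} for the empty exposure therefore gives $\mathrm{Inf}_z\le C\sum_{y\in N_\rho(z)}\Pro[y\text{ is pivotal}]$. On the other hand, by Lemma \ref{l.mom} and Jensen's inequality,
\[
\frac{d}{d\ell}\pi_\ell(n)=\sum_y\E\big[\Phi'(\psi_y)\un_{y\text{ is pivotal}}\big]\ge c\sum_y\Pro[y\text{ is pivotal}].
\]
Since $1-\pi_\ell(n)\ge\Pro[\omega_0=0]\ge c$, we conclude that $\frac{d}{d\ell}\log\pi_\ell(n)\ge cn^\alpha$. Integrating gives $\pi_{\ell_c-t}(n)\le\exp(-ctn^\alpha)$.

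Finally, decompose a path at its last visit to $\partial\Lambda_{n_0+\rho+1}$. Finite range gives, for $n>n_0+\rho+1$,
\[
\pi_\ell(n)\le Cn_0^{d-1}\,\pi_\ell(n_0)\,\pi_\ell(n-n_0-\rho-1).
\]
Take $\ell=\ell_c-t$ and $n_0=\lceil C_1t^{-2/\alpha}\rceil$. If $C_1$ is large then $Cn_0^{d-1}\pi_\ell(n_0)\le1/2$, and iterating proves the second bound.
\end{proof}

\end{document}
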